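\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ep}{\epsilon}
\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\pf}{\noindent{\bf Proof.}\, }
\newcommand{\qed}{\hfill $\Box$ \medskip}

\title{The additive term for independent transversals\\ in locally sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a multipartite graph with maximum degree $\Delta$, in which no vertex has more than $\mu$ neighbors in any one part. Loh and Sudakov proved that if $\mu=o(\Delta)$, then parts of size $(1+o(1))\Delta$ guarantee an independent transversal. We show that parts of size $\Delta+C\mu$ suffice, where $C$ is an absolute constant. This additive term has the correct order of magnitude for all $1\le\mu\le\Delta$. The case $\mu=1$ answers a question of Loh and Sudakov. It also shows that a list coloring conjecture of Reed, which is false as stated, is true up to an additive constant. We deduce a similar bound for transversals with no cliques of size $s$.
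\end{abstract}

\section{Introduction}

Let $G$ be a finite graph whose vertex set is partitioned into parts $V_1,\ldots,V_r$. An \emph{independent transversal} is an independent set with exactly one vertex in each part. Edges inside a part play no role, so we assume that there are none. Bollob\'as, Erd\H{o}s and Szemer\'edi \cite{BES} asked how large the parts must be, in terms of the maximum degree $\Delta$, to guarantee such a set. Haxell \cite{Ha} proved that size $2\Delta$ is enough. Szab\'o and Tardos \cite{ST} showed that size $2\Delta-1$ is not, using a suitably partitioned disjoint union of copies of $K_{\Delta,\Delta}$.

Smaller parts suffice if one bounds the \emph{local degree}, the largest number of neighbors of a vertex in a single part. List coloring is the main example. Suppose that each color in the list of a vertex appears in the lists of at most $\Delta$ of its neighbors. Then a proper coloring from the lists is an independent transversal in an auxiliary graph with maximum degree at most $\Delta$ and local degree at most $1$. Reed \cite{Re} conjectured that lists of size $\Delta+1$ always suffice. Bohman and Holzman \cite{BH} disproved this, while Reed and Sudakov \cite{RS} showed that size $(1+o(1))\Delta$ is enough.

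Loh and Sudakov \cite{LS} extended the last result to all graphs with local degree $o(\Delta)$. Their theorem has since been strengthened in two directions. Glock and Sudakov \cite{GS} and Kang and Kelly \cite{KK} replaced the maximum degree by the average degree in each part. Chakraborti and Tran \cite{CT} found an almost complete packing of independent transversals, and Zhang \cite{Zh} recently found a complete one. All these results require parts of size $(1+o(1))\Delta$.

This paper concerns the error term. Let $M(\Delta,\mu)$ be the least integer $M$ such that parts of size $\Delta+M$ guarantee an independent transversal in graphs with maximum degree at most $\Delta$ and local degree at most $\mu$. Loh and Sudakov noted that their method gives $M(\Delta,1)\le\Delta^{1-\ep}$ for some $\ep>0$ and large $\Delta$, and we know of no stronger bound in the literature. They asked whether $M(\Delta,1)$ is bounded by an absolute constant. We prove that it is, and we determine the order of $M(\Delta,\mu)$ in the whole range.

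\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for all positive integers $\Delta$ and $\mu$. If $G$ has maximum degree at most $\Delta$, local degree at most $\mu$, and parts of size at least $\Delta+C\mu$, then $G$ has an independent transversal.
\end{theorem}

In particular, lists of size $\Delta+C$ suffice in Reed's problem. The next statement shows that Theorem \ref{main} is best possible apart from the value of $C$.

\begin{proposition}\label{lower}
For $1\le\mu\le\Delta$ we have $M(\Delta,\mu)\ge\max\{1,\lfloor\mu/2\rfloor\}$. If $\mu$ divides $\Delta$ and $\Delta\ge2\mu^2$, then $M(\Delta,\mu)\ge2\mu$.
\end{proposition}

The second theorem of \cite{LS}, on transversals that induce no $K_s$, improves in the same way.

\begin{theorem}\label{cliquefree}
Let $s\ge2$. If $G$ has maximum degree at most $\Delta$, local degree at most $\mu$ with $\mu\ge1$, and parts of size at least $\lfloor\Delta/(s-1)\rfloor+C\mu$, then $G$ has a $K_s$-free transversal.
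\end{theorem}

There are two obstacles to proving Theorem \ref{main} by the semi-random method. First, when $G$ is close to a union of cliques, the random fluctuations exceed the available slack. We separate the near-cliques from the other vertices and treat them with flows and Hall's theorem. Second, even where the fluctuations have the right order, controlling them in every part would cost a factor $\log(\Delta/\mu)$. We therefore allow some parts to fall short, and make sure that their deficits can be passed to other parts through the near-cliques.

The next section develops the probabilistic tools. Section \ref{sec:reduce} normalizes the problem and splits the graph into sparse vertices and near-cliques. These are handled in Sections \ref{sec:sparse} and \ref{sec:dense}, and combined in Section \ref{sec:combine}. Section \ref{sec:rest} proves Proposition \ref{lower} and Theorem \ref{cliquefree}, and we end with some open problems. For a weight function $w$ we write $w(A)=\sum_{v\in A}w_v$. The part containing $v$ is $W(v)$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless a subscript says otherwise.

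\section{Probabilistic tools}\label{sec:tools}

We use two classical results. \emph{McDiarmid's inequality} \cite{Mc} states that if $X$ is a function of independent variables, and changing the $i$-th variable changes $X$ by at most $b_i$, then $\pr{|X-\E{X}|>u}\le2\exp(-2u^2/\sum b_i^2)$. \emph{Gale's theorem} \cite{Ga} concerns an undirected network with a real demand $z_a$ at each node $a$. If $z(S)$ is at most the capacity of the cut $(S,\bar S)$ for every set $S$ of nodes, then there is a flow within the capacities whose net inflow at every $a$ is at least $z_a$.

\subsection{Random independent sets}

Let $\mathcal H$ be a finite graph, whose vertices we call \emph{items}. Let $m$ be a positive weight function with $m(N[i])\le1/8$ for every closed neighborhood $N[i]$; items of weight zero are always discarded. By Brouwer's theorem there is a vector $\pi$ with $m\le\pi\le2m$ and $\pi_i=m_i/\prod_{j\in N(i)}(1-\pi_j)$. \emph{Propose} each item $i$ independently with probability $\pi_i$, and let $\bT$ be the set of proposed items with no proposed neighbor. Then $\pr{i\in\bT}=m_i$, so we call the $m_i$ \emph{marginals}. For every independent set $I$,
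\begin{equation}\label{products}
\prod_{i\in I}m_i\le\pr{I\subseteq\bT}\le2^{|I|}\prod_{i\in I}m_i .
\end{equation}

\begin{lemma}\label{cov}
Let $\mathcal W$ be a clique of $\mathcal H$ with $m(N(i)\cap\mathcal W)\le\delta$ for all $i\notin\mathcal W$. If $m(\mathcal A)\le1$ and $m(\mathcal A\cap\mathcal W)\le\delta$, then the events that $\bT$ meets $\mathcal A$ and that $\bT$ meets $\mathcal W$ have covariance $O(\delta)$ in absolute value.
\end{lemma}

\pf Let $E$ be the first event. The covariance is $\sum_{i\in\mathcal W}m_i(\pr{E\mid i\in\bT}-\pr{E})$. Conditioning on $i\in\bT$ amounts to proposing $i$ and withdrawing all proposals in $N(i)$. This affects $E$ only if $i\in\mathcal A$, or if there are proposed items $j\in\mathcal A$ and $k\in N[j]\cap N[i]$. The first case contributes at most $\delta$. In the second, a pair $(j,k)$ contributes $m(N[k]\cap\mathcal W)$, which is at most $\delta$ unless $k\in\mathcal W$. The expected number of proposed pairs with $j\in\mathcal A$ and $k\in N[j]$ is $O(1)$, and the expected number of those with $k\in\mathcal W$ is $O(\delta)$. \qed

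\subsection{Rounding}

We need a form of the Local Lemma in which a few bad events may occur. It is a variant of the theorem of Harris and Srinivasan \cite{HS} on fractional hitting sets, and we include a proof.

\begin{lemma}\label{lll}
Consider finitely many events $E$, each determined by a nonempty subset $v(E)$ of a finite set of independent variables. Let $\rho>1$ and $p_E=\pr{E}\rho^{|v(E)|}$. Suppose that finitely many nonnegative weight functions $\nu$ on the events satisfy
\[
\sum_E\nu(E)p_E\le\frac12\ \text{ for each }\nu,\qquad
\sum_\nu\sum_{E:\,i\in v(E)}\nu(E)p_E\le\frac{1-1/\rho}2\ \text{ for each variable }i.
\]
Then, with positive probability, the events that occur have total $\nu$-weight less than $1$ for every $\nu$.
\end{lemma}

\pf For a set $J$ of variables, let $F_\nu^J=\sum_{v(E)\subseteq J}\nu(E)\one_E$. For a set $\mathcal N$ of weight functions, let $Z(J,\mathcal N)=\mathbb E\prod_{\nu\in\mathcal N}(1-F^J_\nu)_+$. Since $Z(\emptyset,\mathcal N)=1$, it suffices to prove by induction on $|J|$ that $Z(J,\mathcal N)\ge Z(J',\mathcal N)/\rho$, where $J'=J\setminus\{i\}$. For every $E$ and every $\nu\in\mathcal N$, independence and induction give
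\[
\mathbb E\Big[\one_E\prod_{\nu'\in\mathcal N-\nu}(1-F^{J'}_{\nu'})_+\Big]\le\pr{E}\,Z(J'\setminus v(E),\mathcal N-\nu)\le p_E\,Z(J',\mathcal N-\nu).
\]
The first hypothesis now yields $Z(J',\mathcal N)\ge Z(J',\mathcal N-\nu)/2$. Changing one factor at a time,
\[
Z(J',\mathcal N)-Z(J,\mathcal N)\le\sum_{\nu\in\mathcal N}\sum_{E:\,i\in v(E)}\nu(E)p_E\,Z(J',\mathcal N-\nu)\le(1-1/\rho)Z(J',\mathcal N),
\]
as required. \qed

Consider a finite family of functions $f$, each equipped with a vector $c_f$ with entries in $[0,1]$ and a \emph{threshold} $t_f\ge1$. A collection of \emph{monitors} is a finite collection of nonnegative weight functions $\nu$ on this family such that
\begin{equation}\label{monitor}
\sum_f\nu(f)e^{-t_f}\le1\ \text{ for each }\nu,\qquad\sum_\nu\sum_f\nu(f)c_f(i)e^{-t_f}\le1\ \text{ for each }i.
\end{equation}
In the next proof we group variables by the size of their influence, as Harvey \cite{Hv} did for linear functions.

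\begin{lemma}\label{coins}
Let $0<\ep<1/2$. Suppose that each $f$ is a function of independent fair coins, that coin $i$ changes $f$ by at most $c_f(i)$, and that \eqref{monitor} holds. Then for some outcome, the set of $f$ with $|f-\E{f}|>\ep\sum_ic_f(i)+100\ep^{-2}t_f$ has weight less than $1$ under every monitor.
\end{lemma}

\pf Fix $f$. Let $I_j=\{i:c_f(i)>2^{-j}\}$ and $N_j=|I_j|$, and let $X_j$ be the conditional expectation of $f$ given the coins in $I_j$. Let $E_{f,j}$, for $j\ge1$, be the event that
\[
|X_j-X_{j-1}|>\tfrac\ep2\,2^{-j}N_j+40\ep^{-2}2^{-j/2}t_f .
\]
We have $I_0=\emptyset$ and $\sum_{j}2^{-j}N_j\le2\sum_ic_f(i)$. Hence $f$ has the required deviation if none of these events occurs, and only finitely many of them are nonempty. Apply McDiarmid's inequality to the coins in $I_j\setminus I_{j-1}$. With $\rho=e^{\ep^2/8}$, it gives
\[
\pr{E_{f,j}}\rho^{N_j}\le2\exp(-20\ep^{-1}2^{j/2}t_f)\le\tfrac{\ep^2}{32}\,4^{-j}e^{-t_f}.
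\]
Since $2^jc_f(i)>1$ for $i\in I_j$, Lemma \ref{lll} applies with $\nu(E_{f,j})=\nu(f)$. \qed

We return to the random set $\bT$. A \emph{test} is a function $f$ on the independent sets of $\mathcal H$, together with a vector $c_f\ge0$ such that $|f(T)-f(T\setminus\{i\})|\le c_f(i)$ for all $T$ and $i$. Its \emph{mass} is $\|f\|=\sum_im_ic_f(i)$, and we put $\dev_f(T)=|f(T)-\E{f(\bT)}|$. The proof of the next lemma uses repeated halving, as in \cite{Al,LS}.

\begin{lemma}\label{round}
There is an absolute constant $A_0$ with the following property. Given $0<\eta<1/2$ and tests with $c_f\le1$ satisfying \eqref{monitor}, there is an independent set $T$ for which the set of $f$ with $\dev_f(T)>\eta\|f\|+\eta^{-A_0}t_f$ has weight less than $1$ under every monitor.
\end{lemma}

\pf For an arbitrary vector $\pi$ of proposal probabilities, let $F_f(\pi)$ be the expected value of $f$ on the set of proposed items with no proposed neighbor. Let $G_f(\pi)=\sum_i\pi_ic_f(i)$. Both are multilinear in $\pi$. Start from the vector defining $\bT$, rounded down to dyadic rationals so that each $F_f$ changes by at most $1$. Initially $G_f\le2\|f\|$ and $\pi(N(i))\le1/4$.

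We perform steps $k=\ldots,3,2,1$. Before step $k$ all entries of $\pi$ are multiples of $2^{-k}$, and the step adds $\pm2^{-k}$ to each odd multiple according to a fair coin. This preserves $F_f$ and $G_f$ in expectation, and no entry more than doubles. At the end $\pi$ is a $0/1$ vector, which determines $T$.

Let $D$ be the maximum of $\pi(N(i))$ over the support of $\pi$ before step $k$. Coin $i$ changes $F_f$ and $G_f$ by at most
\[
2^{1-k}\Big(c_f(i)+2\sum_{j\in N(i)}\pi_jc_f(j)\Big)\le2^{1-k}(1+2D),
\]
and the left sides sum over the coins to at most $2(1+2D)G_f$. After division by $2^{1-k}(1+2D)$, these influences satisfy \eqref{monitor}. Multiply the monitors by $2^{k+1}$, add $O(k)$ to the thresholds, and apply Lemma \ref{coins} with a parameter $\ep_k$. Outside a set of tests of weight less than $2^{-k-1}$ under every monitor, $F_f$ and $G_f$ change by at most
\begin{equation}\label{steperror}
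(1+2D)\big(2\ep_kG_f+O(2^{-k}\ep_k^{-2}k\,t_f)\big).
\end{equation}

Let $k_0=\lceil8\log_2(1/\eta)\rceil+k_1$, where $k_1$ is a large absolute constant. For $k>k_0$ take $\ep_k=2^{-k/4}$. In these steps we also include the functions $\pi(N(i))$ for $i$ in the support, each with its own monitor and threshold $k+1$. This is allowed while $D\le1$, because a coin then affects at most $2^k$ of them. So $D$ grows by at most $2\ep_kD+O(k2^{-k/2})$, and it stays below $1$. For a test that is never exceptional, the errors \eqref{steperror} of these steps add up to $O(2^{-k_0/4})(\|f\|+t_f)$. In particular $G_f\le3\|f\|+t_f$ afterwards.

In the last $k_0$ steps we have $D\le2^{k_0}$ and $G_f\le2^{k_0}(3\|f\|+t_f)$. With $\ep_k=2^{-3k_0}$, their errors add up to $O(k_02^{-k_0})\|f\|+2^{O(k_0)}t_f$. This proves the lemma. \qed

\subsection{Errors that can be rerouted}

Fix $\delta>0$. An \emph{$L$-bounded system} consists of
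\begin{itemize}
\item a symmetric nonnegative matrix $\Gamma$, indexed by \emph{nodes}, with entries at most $L\delta$ and row sums at most $1$;
\item at most $L$ \emph{node tests} for each node, such that $\sum_fc_f(i)\le L$ for each item $i$, where the sum is over all node tests;
\item \emph{local tests}, such that each item $i$ has $c_f(i)\ne0$ for at most $\delta^{-L}$ of them.
\end{itemize}
We require $c_f\le L\delta$ for both kinds of test. For a set $S$ of nodes, put $\partial S=|S|-\sum_{a,b\in S}\Gamma(a,b)$.

\begin{corollary}\label{tool}
There is an absolute constant $A\ge1$ such that the following holds for $0<\eta<1/2$.
\begin{enumerate}[(a)]
\item Given tests with $c_f\le1$ and thresholds $t_f\ge1$ such that $\sum_fc_f(i)e^{-t_f}\le1$ for all $i$, there is an independent set $T$ with $\dev_f(T)\le\eta\|f\|+\eta^{-A}t_f$ for all of them.
\item For every $L$ there is $B=B(L,\eta)$ with the following property. If $\delta$ is sufficiently small in terms of $L$ and $\eta$, and we are also given an $L$-bounded system, then $T$ can be chosen so that in addition
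\begin{equation}\label{errors}
\dev_f(T)\le\eta\|f\|+\begin{cases}B\delta\log(1/\delta)&\text{for local tests,}\\ z_a&\text{for node tests at }a,\end{cases}
\end{equation}
where $z\ge0$ and
\begin{equation}\label{small}
z(S)\le B\delta|S|+\eta\,\partial S\quad\text{for every set $S$ of nodes.}
\end{equation}
\end{enumerate}
\end{corollary}

\pf We apply Lemma \ref{round}. The three kinds of test can be treated separately, at the cost of adding $2$ to all thresholds. Each test in (a) gets its own monitor, of weight $1$. So does each local test, divided by $L\delta$ and with threshold $L\log(1/\delta)$. By rescaling, and by repeating the construction below $L$ times with larger thresholds, we may assume that $L=1$ for the node tests. Write $f_a$ for the test at $a$.

Let $\Lambda$ be large in terms of $\eta$, and put $t=\log\Lambda+10$ and $J=\lceil\log(1/\delta)\rceil$. For $1\le j\le J$ take a copy $(a,j)$ of $f_a/\delta$ with threshold $jt$. Each $(a,J)$ gets its own monitor.

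For $j<J$ put $\rho=\Lambda j^2\delta$, so that $2\delta\le\rho\le j^{-2}$. We choose distinct \emph{centers} $h$ and vectors $\xi_h$ greedily. Let $\xi$ be the sum of the vectors chosen so far. If for some non-center $h$ the vector $\xi_h(b)=\min\{\Gamma(h,b),\rho-\xi(b)\}$ has sum at least $1/2$, make $h$ a center. At the end $\xi\le\rho$. Call $b$ \emph{saturated} if $\xi(b)\ge\rho/2$. Every non-center then sends $\Gamma$-weight less than $1/2$ to unsaturated nodes. Each center gives a monitor
\[
\nu_h(a,j)=j^2\sum_b\xi_h(b)\Gamma(b,a).
\]
Level $j$ contributes at most $\Lambda j^4e^{-jt}$ to the second sum in \eqref{monitor}, and level $J$ contributes at most $e^{-Jt}/\delta$. So \eqref{monitor} holds.

Let $T$ be given by Lemma \ref{round}, and let $\mathcal B_j$ be the set of $a$ for which $(a,j)$ is exceptional. Then $\mathcal B_J=\emptyset$. With $K=\eta^{-A_0}t$, \eqref{errors} holds for $z_a=K\delta(1+|\{j<J:a\in\mathcal B_j\}|)$.

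Fix $S$ and $j<J$. Call a center \emph{inner} if $\xi_h(S)\ge1/4$, and \emph{outer} otherwise. There are at most $4\rho|S|$ inner centers. For an outer center, $\xi_h(S)$ is at most the $\Gamma$-weight from $h$ to the other side of the cut $(S,\bar S)$, and this weight exceeds $1/4$ if $h\in S$. Thus $S$ contains at most $4\rho|S|+4\partial S$ centers. Using the monitors for the inner centers, we also get
\[
\sum_{b\in S\text{ saturated}}\Gamma(b,\mathcal B_j)\le\frac2\rho\sum_h\sum_{b\in S}\xi_h(b)\Gamma(b,\mathcal B_j)\le\frac2\rho\Big(\frac{4\rho|S|}{j^2}+2\partial S\Big).
\]
A non-center $a$ sends weight at least $\frac12-(1-\Gamma(a,S))$ to the saturated nodes of $S$. Summing over the non-centers in $\mathcal B_j\cap S$, we obtain $|\mathcal B_j\cap S|\le20|S|/j^2+14\,\partial S/\rho$. Therefore $z(S)\le41K\delta|S|+28(K/\Lambda)\partial S$, which gives \eqref{small} for large $\Lambda$. \qed

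\section{Reducing to sparse vertices and near-cliques}\label{sec:reduce}

We will prove Theorem \ref{main} in the following form.

\begin{theorem}\label{normal}
There are absolute constants $C_1$ and $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. Suppose that all parts of $G$ have size $n$, where $\delta^{-1}\le n\le\delta^{-11}$. If $G$ has maximum degree at most $(1-C_1\delta)n$ and local degree at most $\delta n$, then $G$ has an independent transversal.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{main} from Theorem \ref{normal}.}\, If $C\mu\ge\Delta$, apply Haxell's theorem. Otherwise shrink the parts to size $n=\Delta+C\mu$ and put $\delta_1=\mu/n<1/(2C)$. We use Lemma 3.3 of \cite{LS}. It states that if the parts have equal even size, $\Delta$ is large and $\mu>\log^4\Delta$, then one can keep half of each part so that the two degree bounds become $\Delta/2+\Delta^{2/3}$ and $\mu/2+\mu^{2/3}$.

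Apply this as long as the current part size $n$ exceeds $\delta_1^{-10}$, first discarding a vertex from each part if $n$ is odd. The hypotheses hold because the current bounds satisfy $n/2\le\Delta\le n$ and $\mu\ge\delta_1n\ge n^{0.9}$. Each application increases $\Delta/n$ and $\mu/n$ by $O(n^{-1/3})$, so the total increase is $O(\delta_1^{10/3})\le\delta_1$. For large $C$, Theorem \ref{normal} now applies with $\delta=2\delta_1$. \qed

Let $G$ be as in Theorem \ref{normal}, and give each vertex weight $x_v=1/n$. For any weights $w$, let $\tau_w(v)$ be the sum of $w_uw_{u'}$ over ordered pairs of adjacent neighbors $u,u'$ of $v$. We need a version of Reed's dense decomposition (see \cite{MR}). It splits $V(G)$ into a set $V_0$ of \emph{sparse} vertices and disjoint \emph{clusters}, whose vertices are called \emph{dense}. For $v$ in a cluster $K$, let $N^*(v)$ be the set of its neighbors in other clusters, and put
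\[
a_v=x(K\setminus N(v)),\qquad e_v=x(N(v)\cap V_0),\qquad d_v=x(N^*(v)).
\]
We write $a_K=\sum_{v\in K}x_va_v$, and similarly for other quantities defined on $K$.

\begin{lemma}\label{decomp}
For every sufficiently small $\gamma>0$ there is a decomposition such that $\tau_x(v)\le1-\gamma^5$ for all $v\in V_0$, and every cluster $K$ satisfies:
\begin{enumerate}[(i)]
\item $|x(K)-1|\le2\gamma^4$, and $x(K\cap W)\le2\delta$ for every part $W$;
\item $x(N(u)\cap K)\le1-\gamma/2$ for all $u\notin K$;
\item $a_v\le1.1\gamma$ and $e_v+d_v\le a_v+2\gamma^4$ for all $v\in K$, and $a_K+e_K+d_K=O(\gamma^4)$;
\item $1-x(K)\ge C_1\delta+(e_K+d_K-a_K)/x(K)$.
\end{enumerate}
\end{lemma}

\pf Put $\rho(u,v)=1-x(N(u)\cap N(v))$. This satisfies the triangle inequality, because neighborhoods have weight at most $1$. Call $v$ a \emph{core} vertex if $\tau_x(v)>1-\gamma^5$. Then $x(N(v))>1-\gamma^5$ and $\sum_{u\in N(v)}x_u\rho(u,v)<\gamma^5$. Take a maximal set of core vertices $z$ at pairwise $\rho$-distance more than $2\gamma$. The clusters are the disjoint sets $K=\{u:\rho(u,z)\le\gamma\}$.

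Every core vertex $v$ has $\rho(v,z)\le2\gamma$ for some chosen $z$. Averaging $\rho(u,v)+\rho(u,z)$ over $u\in N(v)\cap N(z)$ gives $\rho(v,z)\le3\gamma^5$. So all core vertices are dense.

Markov's inequality gives $x(N(z)\setminus K)\le\gamma^4$. Counting edges leaving $N(z)$ gives $(1-\gamma)x(K\setminus N(z))\le\gamma^5$. These two bounds imply the first half of (i) and (ii). They also imply $x(N(v)\cap K)\ge1-\gamma-\gamma^4$ for $v\in K$, which bounds $a_v$. Counting edges between $K\cap W$ and $K$ then completes (i). Next, $a_K\le x(K)^2-\tau_x(z)+2\gamma^4=O(\gamma^4)$. The rest of (iii), and (iv), follow from $x(K)-a_v+e_v+d_v=x(N(v))\le1-C_1\delta$. \qed

\section{Transversals in graphs with sparse neighborhoods}\label{sec:sparse}

The following is a weighted version of the semi-random argument of \cite{RS,LS}, in which we also control the distribution of the chosen vertices. The items are vertices. A \emph{linear test} has the form $\ell(T)=\sum_{v\in T}\ell_v$ with $\ell_v\ge0$ and $c_\ell(v)=\ell_v$. For weights $w$ we put $\ell(w)=\sum_vw_v\ell_v$.

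\begin{proposition}\label{sparse}
For every $0<\ep<1$ there is $g_0>0$ such that for all $L$ and $0<\eta<1/2$ there is $B$ for which the following holds when $\delta$ is sufficiently small. Let $G$ be a multipartite graph with part sizes and degrees at most $\delta^{-L}$, and with positive weights $s_v\le L\delta$ satisfying
\[
s(W)\le1,\qquad s(N(v)\cap W)\le L\delta,\qquad s(N(v))\le1+g_0,\qquad\tau_s(v)\le1-\ep
\]
for all parts $W$ and vertices $v$. Given an $L$-bounded system of linear tests, there is an independent set $T$ with at most one vertex in each part, which meets every part with $s(W)=1$, such that \eqref{errors} and \eqref{small} hold with $|\ell(T)-\ell(s)|$ and $\ell(s)$ in place of $\dev_\ell(T)$ and $\|\ell\|$.
\end{proposition}

\pf Put $p=\ep/100$ and $g_0=p^2\ep/100$. We choose constants $\Lambda$, $R$ and $1/\eta'$, each large in terms of $\ep,L,\eta$ and the previous ones. Below, $o(1)$ denotes a quantity that can be made arbitrarily small by choosing $\eta'$, and then $\delta$, small.

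We run $R$ rounds, starting with weights $w=s$. In one round, two vertices are adjacent in $\mathcal H$ if they are adjacent in $G$ or lie in the same part, and the marginals are $pw_v$. Let $A_v$ be the event that $v$ has no $G$-neighbor in $\bT$. Let $U_W$ be the event that $\bT$ misses $W$, so that $\pr{U_W}=1-pw(W)$. The new weight of $v\in W$ is
\[
w'_v=(1-p)\,w_v\,\frac{\one_{A_v}}{\pr{A_v}}\,\frac{\one_{U_W}}{\pr{U_W}} .
\]
Vertices of weight zero are discarded. We will see that parts and neighborhoods always have weight at most $2$, so weights at most double in a round. We choose the outcome by Corollary \ref{tool} with parameter $\eta'$, applied to the following tests.
\begin{itemize}
\item For each part $W$, the local test $\sum_{v\in W}w_v\one_{A_v}/\pr{A_v}$, with mean $w(W)$.
\item For each vertex $v$, the local test $\sum_{u\in N(v)}w_u\one_{U_{W(u)}}/\pr{U_{W(u)}}$, with mean $w(N(v))$.
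\item For each given test $\ell$, the tests $\ell(\bT)$ and $\ell(w')$, of the same kind as $\ell$. Their means are $p\ell(w)$ and, by Lemma \ref{cov}, $(1-p+O_{L,R}(\delta))\ell(w)$.
\end{itemize}
The first two have influences $O_{L,R}(\delta)$ and mass $O(1)$. For $\ell(w')$ we may take $c(i)=2\sum_{v\in N(i)\cup W(i)}w_v\ell_v$, which gives mass $O(\ell(w))$. So this is an $O_{L,R}(1)$-bounded system.

By the first test, a part missed in this round has $w'(W)=(1-p)w(W)/(1-pw(W))+o(1)$. Hence all parts keep weight at most $1+o(1)$, and those with $s(W)=1$ keep weight $1+o(1)$ until they are met.

Let $D$ be the maximum weight of a neighborhood. By the second test, its new value is at most $D(1-p)/\min_u\pr{A_u}+o(1)$. In the first round, put $d=s(N(u))\le1+g_0$. The Bonferroni inequalities and \eqref{products} give
\[
\pr{A_u}\ge1-pd+\tfrac12p^2\big(d^2-\tau_s(u)-O_L(\delta)\big)-2p^3\ge1-p+p^2\ep/3 .
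\]
So $D\le1-p^2\ep/4$ after the first round. In later rounds $\pr{A_u}\ge1-pD$, so $D$ shrinks by a factor $1-p^3\ep/5$ per round, up to an additive $o(1)$. After $R$ rounds, $D\le1/(10\Lambda)$.

Let $T'$ be the set of all vertices chosen so far. By the third family of tests, $\ell(T')+\ell(w)=\ell(s)$ and $\ell(w)=(1-p)^R\ell(s)$, up to errors of the form \eqref{errors}--\eqref{small} with $o(1)$ in place of $\eta$ and $\ell(s)$ in place of the mass.

For the last round, the items are the remaining vertices in parts with $s(W)=1$. Now $\mathcal H$ contains only the edges of $G$, and the marginals are $\Lambda w_v$. Apply Corollary \ref{tool} with parameter $\eta/10$ to the given system, and also, in part (a), to the tests $|\bT\cap W|$ with threshold $1$. These have mean and mass at least $\Lambda/2$, so the resulting independent set meets each of these parts. Add one of its vertices from each such part to $T'$. This increases $\ell(T')$ by at most $2\Lambda\ell(w)$ plus the additive error in \eqref{errors}. Since $2\Lambda(1-p)^R<\eta/10$, the proposition follows. \qed

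\section{Transversals in graphs close to a union of cliques}\label{sec:dense}

In this section $V(G)$ has two partitions, into parts and into clusters. As before, $N^*(v)$ is the set of neighbors of $v$ in other clusters. We call these neighbors \emph{external}.

\begin{proposition}\label{dense}
There is an absolute constant $\ep_1>0$ with the following property. Let $\delta>0$, and suppose that weights $y_v\ge0$ and numbers $\sigma_v\in[\delta,\ep_1]$ satisfy
\[
y(N^*(v))\le\sigma_v,\qquad y(W\cap K)\le\delta,\qquad y(K)\le1,\qquad y(W)\ge1+5\delta+5\sum_{v\in W}y_v\sigma_v^{1.1}
\]
for all vertices $v$, parts $W$ and clusters $K$. Then $G$ has an independent transversal of its parts.
\end{proposition}

Without external edges this follows from Hall's theorem. We will remove the external edges by random sampling, and repair the weights with flows. Sampling that preserves Hall's condition was studied by Goel, Kapralov and Khanna \cite{GKK} for regular bipartite graphs.

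\subsection{Counting cuts}

Cuts are often counted by means of a random subgraph or a random contraction; see Karger \cite{Ka}. We need a count whose cost per node is only of order $\delta$. Let $y$ be a symmetric nonnegative weight function on pairs of distinct nodes. A nonempty set $S$ is \emph{$c$-connected} if $y(S',S\setminus S')\ge c$ whenever $\emptyset\ne S'\subsetneq S$. The \emph{side} of a node is whichever of $S$ and $\bar S$ contains it.

\begin{lemma}\label{count}
Let $0\le y^\circ\le y$ be symmetric, with all entries at most $2\delta$, and let $R$ be a set of nodes of $y^\circ$-degree at most $2$. Let $\mathcal S$ be a family of $c$-connected sets, for each of which every node of $R$ sends $y^\circ$-weight at least $1/4$ to its own side. Then for $t\ge2/c$ and every node $a$,
\[
\sum_{S\in\mathcal S,\ S\ni a}\exp\Big(-(t+48)\,y(S,\bar S)-2e^{-ct/2}\big(|S\setminus R|+72\delta|S|\big)\Big)\le1 .
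\]
\end{lemma}

\pf Form a random graph on the nodes. Each node of $R$ sends two independent \emph{pointers} to nodes chosen proportionally to $y^\circ$. In addition, edges arrive on each pair at rate $ty$ during one unit of time. It suffices to show that each term is at most the probability that $S$ is a component of this graph.

A pointer crosses the cut with some probability $u\le7/8$, and then $1-u\ge e^{-3u}$. These probabilities sum to at most $16y(S,\bar S)$. So with probability at least $\exp(-(t+48)y(S,\bar S))$, no pointer or edge crosses the cut. Condition on this. The pointers remain independent, and each takes any given value with probability at most $8\delta$.

Let $k$ be the number of components formed by the pointers in $S$. Suppose that the set of nodes reachable along pointers from a given node lies in $R$ and has size $\ell$. When we explore this set, $\ell+1$ of its $2\ell$ pointers lead to nodes already seen. For $\ell\le1/(64\delta)$ this has probability at most $4^\ell(8\delta\ell)^{\ell+1}\le8\delta\ell\,2^{-\ell}$. Count each component inside $R$ by giving its nodes the reciprocal of its size. This gives $\E{k}\le|S\setminus R|+(8\delta+64\delta)|S|$.

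While $S$ has $j\ge2$ components, edges merging two of them arrive at rate at least $tcj/2$. So the time needed to connect $S$ is dominated by the maximum of $k-1$ independent exponential variables of rate $ct/2$. Thus $S$ becomes connected with probability at least $(1-e^{-ct/2})^{k-1}\ge\exp(-2e^{-ct/2}k)$, and Jensen's inequality completes the proof. \qed

\subsection{The procedure}

We now prove Proposition \ref{dense}. The \emph{nodes} are the parts and the clusters, and we view each vertex as an edge joining its part to its cluster. The sets $W\cap K$ are called \emph{cells}.

Multiply each $y_v$ by $1-2\delta-2\sigma_v^{1.1}$, and then scale down each part suitably. This gives weights $y^0$ with
\[
y^0(W)=1+\lambda(W),\qquad y^0(K)\le1-\lambda(K),\qquad\text{where }\lambda(a)=\delta+\sum_{v\in a}y^0_v\sigma_v^{1.1}.
\]
Call a cluster \emph{light} if $y^0(K)<0.95$, and increase $\lambda(K)$ by $0.01$ for such clusters. The inequality for $y^0(K)$ remains true.

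For $b=\ep_1^{1.1^j}$ with $j\ge0$, \emph{class $b$} consists of the vertices with $b^{1.1}<\sigma_v\le b$. We process the nonempty classes in decreasing order of $b$, so that always $b\ge\delta$. With $A$ from Corollary \ref{tool}, put
\[
w=b^{0.9},\qquad c=b^{0.4},\qquad\eta=b^{1/(100A)},\qquad\vartheta=1000\eta,\qquad J=\lceil2\log_2(1/b)\rceil .
\]
The sum of $J\vartheta$ over all classes is arbitrarily small if $\ep_1$ is small.

The current weight $y_v$ is the sum of a \emph{loose} weight, initially $y^0_v$, and a \emph{safe} weight, initially $0$. For class $b$ we perform $J$ steps, and then delete its remaining loose weight. A step uses a set $T$ of vertices of class $b$ with positive loose weight, no two of which are external neighbors or lie in the same cell. It has three phases.
\begin{enumerate}
\item Set the weights of all external neighbors of $T$ to zero. Call the result $y^-$.
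\item Halve the loose weights in class $b$, and add $w$ to the safe weight of each vertex of $T$. Call the result $y'$, and note that $y'\ge y^-/2$.
\item Multiply both weights of each vertex by a factor in $[1-2\vartheta,1+2\vartheta]$.
\end{enumerate}
We will show that each step can be performed so that:
\begin{enumerate}[(P1)]
\item at each node, the total weight and the weight in class $b$ differ by at most $3\eta$ between $y$ and $y'$, and between $y$ and $y^-$;
\item over the whole step, each part $W$ loses weight at most $\eta\lambda(W)$, and each cluster $K$ gains weight at most $\eta\lambda(K)$.
\end{enumerate}

It follows that the invariants below hold at all times. The loose weight of $v$ is at most $2y^0_v$. The weight of a node is within $0.01$ of its initial value. A union of classes with initial weight at most $0.01$ at a node has weight at most $0.03$ there. Finally, a vertex with positive safe weight has no external neighbor of positive weight.

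The loose weight deleted from $v$ at the end of its class is at most $2b^2y^0_v\le\sigma_v^{1.1}y^0_v/2$. So by (P2), the final weights satisfy $y(W)\ge1$ and $y(K)\le1$, and their support spans no external edge. By Hall's theorem we can pick a vertex of the support in each part, all from different clusters. These form an independent transversal.

\subsection{Performing one step}

Let $\mathcal S$ be the family of $c$-connected sets of nodes for which every non-light node sends $y$-weight at least $0.4$ to its own side. We claim that every $S\in\mathcal S$ satisfies
\begin{equation}\label{budget}
\lambda(S)\ge b^{0.37},
\end{equation}
and that for every node $a$,
\begin{equation}\label{entropy}
\sum_{S\in\mathcal S,\ S\ni a}\exp\big(-(b^{-1/2}+48)\,y(S,\bar S)-\lambda(S)\big)\le1 .
\end{equation}

For \eqref{budget} we may assume that $S$ has no light node. Let $a\in S$ minimize $\ell=\lambda(a)$. Call a class $b'$ \emph{heavy} if $(b')^{1.21}\ge100\ell$. The heavy classes have initial weight at most $0.01$ at $a$. So $a$ sends weight at least $0.37$ into $S$ through the other classes. In any cell, these classes have loose weight at most $2\delta\le2\ell$. Their safe weight in the cell is at most $\sum O((b')^{0.9}\log(1/b'))=O(\ell^{0.7})$. Hence $\lambda(S)\ge\ell|S|=\Omega(\ell^{0.3})$, which proves \eqref{budget} if $100\ell>b^{1.21}$. Otherwise every class with safe weight is heavy, so $|S|=\Omega(1/\ell)$ and $\lambda(S)=\Omega(1)$.

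For \eqref{entropy}, apply Lemma \ref{count} with $t=b^{-1/2}$, with $y^\circ$ the loose weight, and with $R=\{a:100\lambda(a)\le b^{1.21}\}$. Nodes of $R$ are not light and have safe weight at most $0.03$, so the hypotheses hold. Moreover $|S\setminus R|+\delta|S|=O(b^{-1.21})\lambda(S)$, while $ct=b^{-0.1}$.

We choose $T$ by Corollary \ref{tool}(a). The items are the vertices of class $b$ with positive loose weight. Two are adjacent if they are external neighbors or share a cell. The marginal of an item is its loose weight divided by $2w$. An external neighbor of an item has only loose weight, so if this weight is positive then the neighbor belongs to an unfinished class. Hence a vertex loses its weight in the first phase with probability at most $b/w\le\eta$.

For any set $F$ of vertices, $y'(F)$ and $y^-(F)$ are therefore tests whose means are within $\eta y(F)$ of $y(F)$. Their influence vector is $w\one_{i\in F}+y(N^*(i)\cap F)$, and their mass is at most $y(F)$. We divide these tests by $2w$ and use the following sets $F$:
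\begin{itemize}
\item the vertices at a node, and the vertices of class $b$ at a node, with threshold $3$;
\item for $S\in\mathcal S$, the vertices whose part is in $S$ and whose cluster is not, and the vertices whose cluster is in $S$ and whose part is not, with threshold $3+(b^{-1/2}+48)y(S,\bar S)+\lambda(S)$.
\end{itemize}
The influence of an item is spread over vertices with total amount $w+y(N^*(i))\le2w$. By \eqref{entropy}, each vertex $v$ has $\sum_{F\ni v}e^{-t_F}\le6e^{-3}$. So the corollary applies, and gives $T$ with
\begin{equation}\label{accurate}
|y'(F)-y(F)|,\ |y^-(F)-y(F)|\le2\eta\,y(F)+2b^{0.89}t_F
\end{equation}
for all these sets. In particular (P1) holds.

It remains to choose the factors in the third phase. Put
\[
z_W=y(W)-y'(W)-\eta\lambda(W),\qquad z_K=y'(K)-y(K)-\eta\lambda(K).
\]
Raising the weight of a vertex is a flow from its cluster to its part, and lowering it is a flow in the other direction. Give $v$ capacity $\vartheta y^-_v\le2\vartheta y'_v$. By Gale's theorem, (P2) can be achieved provided that
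\[
V(S):=z(S)-\vartheta\,y^-(S,\bar S)\le0\quad\text{for all }S.
\]
Vertices with both nodes in $S$ cancel in $z(S)$. So for $S\in\mathcal S$, \eqref{accurate} and \eqref{budget} give
\begin{equation}\label{goodcuts}
V(S)\le-\eta\lambda(S)/2+O(b^{0.89})\le-2\vartheta c .
\end{equation}

Suppose that $V$ is positive on some set. Choose a family of disjoint nonempty sets maximizing $\sum(V(S)+2\vartheta c)$. Some member $S$ has $V(S)+2\vartheta c>0$. We show that $S\in\mathcal S$, contradicting \eqref{goodcuts}.

Splitting $S$ into $S'$ and $S''$ changes the sum by $2\vartheta(c-y^-(S',S''))$, so $S$ is $c$-connected. Now let $a$ be a non-light node. Then $y^-(a)\ge0.93$ and $|z_a|\le4\eta=0.004\vartheta$, and in particular $S\ne\{a\}$.
\begin{itemize}
\item If $a\in S$, then deleting $a$ from $S$ does not increase the sum. So $y^-(a,S)\ge y^-(a,\bar S)-0.004$.
\item If $a$ lies in no member, then adding it to $S$ shows that $y^-(a,\bar S)\ge y^-(a,S)-0.004$.
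\item If $a$ lies in another member $S'$, then moving it to $S$ shows that $y^-(a,S')\ge y^-(a,S)-c$.
\end{itemize}
In each case $a$ sends weight at least $0.4$ to its own side. This completes the proof of Proposition \ref{dense}. \qed

\section{Combining the two cases}\label{sec:combine}

We now prove Theorem \ref{normal}. Choose constants in the order
\[
1\gg\gamma\gg g\gg\eta\gg1/C_1\gg\delta_0,
\]
and take the decomposition from Lemma \ref{decomp}. We first run one random round, which creates some slack in the clusters. We then apply Proposition \ref{sparse} to the sparse vertices and Proposition \ref{dense} to the dense ones.

For a part $W$, let $\sum'$ denote a sum over the dense vertices $v\in W$, with $K$ standing for the cluster of $v$. Put
\[
\theta_W=x(W\cap V_0),\qquad h_W=\theta_W+{\sum}'x_v(a_v+d_v+e_v),\qquad H_W=h_W+{\sum}'x_v(a_K+d_K+e_K+h_K),
\]
where $h_K=\sum_{u\in K}x_uh_{W(u)}$. All masses associated with $W$ will be bounded in terms of $H_W$. The nodes of our bounded systems are the parts, and
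\[
\Gamma(W,W')=\sum_K x(W\cap K)\,x(W'\cap K)/x(K).
\]
This matrix has entries at most $3\delta$ and row sums $1-\theta_W$.

\subsection{The first round}

Put $p=10\gamma$. There are two kinds of item:
\begin{itemize}
\item a sparse vertex $u$, with marginal $p(1+g)x_u$;
\item a nonadjacent pair $\{u,v\}$ from one cluster and two different parts, with marginal $8x_ux_v$.
\end{itemize}
A pair fills two parts while using only one cluster. This will compensate for clusters of weight more than $1$.

An item \emph{touches} the parts containing its vertices. It \emph{hits} the neighbors of its vertices, and a pair also hits its whole cluster. Let $Q_i$ be the set of vertices hit by $i$, and let $Q_i^+$ be the union of $Q_i$ and the parts touched by $i$. Distinct items $i,j$ are adjacent if $j$ contains a vertex of $Q_i^+$. This relation is symmetric, and $m(N[i])=O(\gamma)$.

Let $A_v$ be the event that no item of $\bT$ hits $v$, and let $U_W$ be the event that none touches $W$. The pairs containing $v$ have total marginal between $8x_v(a_v-2\delta)$ and $8x_va_v\le9\gamma x_v$. Hence the total marginal $r_v$ of the items hitting $v$ satisfies
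\[
r_v\le p(1+g)\quad(v\in V_0),\qquad r_v\le p(1+g)e_v+9\gamma d_v+4a_K\quad(v\in K).
\]
Also $\beta_W=1-\pr{U_W}$ is $O(\gamma h_W+\sum'x_va_v)$, and $\beta_W\ge p(1+g)\theta_W+8\sum'x_va_v-16\delta$.

If $x(Q)=O(1)$ and $x(Q\cap W)=O(\delta)$, then the items that touch $W$ and contain a vertex of $Q$ have total marginal $O(\delta)$, by Lemma \ref{decomp}(i). So Lemma \ref{cov} shows that $U_W$ has covariance $O(\delta)$ with each event $A_u\cap A_v$, and with $U_{W'}$ for $W'\ne W$.

For a dense vertex $v\in W$ put
\[
\omega_v=gh_W/2,\qquad\zeta_v=(1-\gamma^2)e_v+\tfrac34d_v-7a_v-\omega_v .
\]
These corrections distribute the slack between parts and clusters. For sparse and dense $v\in W$, respectively, define
\[
\hat s_v=\frac{(1-p)(1+g)x_v\one_{A_v}}{\pr{A_v}(1-\beta_W)},\qquad
\hat y_v=\frac{(1+\zeta_v)x_v\one_{A_v}}{\pr{A_v}(1-\beta_W)} .
\]
Let $Y_K=\sum_{v\in K}\hat y_v\one_{U_{W(v)}}$, which is always at most $1+O(\gamma)$. The new weights are
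\[
s_v=\hat s_v\one_{U_W}\quad(v\text{ sparse}),\qquad y_v=(2-Y_K)\hat y_v\one_{U_W}\quad(v\in K).
\]
Then $y(K)=Y_K(2-Y_K)\le1$ and $s_v\le2x_v$, and each $y_v$ is either zero or between $0.9x_v$ and $3x_v$. Finally, let
\[
Z_W=\hat s(W)+{\sum}'(2-Y_K)\hat y_v\big(1-(1+4g)s(N(v))\big).
\]
If $W$ is untouched, this is its new weight, minus an allowance for the dense vertices that will later be lost to sparse neighbors.

\begin{lemma}\label{mean}
For every part $W$ we have $\E{Z_W}\ge1+\frac12\sum'x_vd_v+\frac g4H_W+\frac13C_1\delta$.
\end{lemma}

\pf Fix a dense vertex $v\in W\cap K$. Call a quantity \emph{negligible}, and denote it by $\varepsilon$, if it is
\[
O(\gamma)(a_v+d_v+\omega_v+a_K+d_K+\omega_K)+O(\gamma^3)(e_v+e_K)+O(\delta).
\]
By Lemma \ref{decomp}(iii), the quantities $ge_v$, $(e_v+\gamma^4)(|\zeta_v|+r_v)$ and $r_v^2$ are negligible. Also $\sum_{u\in K}x_u(|\zeta_u|+r_u)=O(\gamma^4)$.

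For $u\in K$ let $r_{uv}\le r_v$ be the total marginal of the items hitting both $u$ and $v$. By \eqref{products}, the covariance of $A_u$ and $A_v$ is at most $r_{uv}+4r_ur_v$. Therefore
\[
\E{Y_K\mid A_v}\le\sum_{u\in K}x_u(1+\zeta_u)\big(1+r_{uv}+O(r_v(r_u+r_v)+\delta)\big)\le x(K)+\zeta_K+\sum_{u\in K}x_ur_{uv}+\varepsilon .
\]
By Lemma \ref{decomp}(ii), the last sum is at most $p(1+g)(1-\gamma/2)e_v+x(K)(9\gamma d_v+4a_K)$. Hence
\begin{equation}\label{load}
\E{2-Y_K\mid A_v}\ge2-x(K)-\zeta_K-4a_K-p(1-\gamma/2)e_v-\varepsilon .
\end{equation}

Next, $Y_K$ is at least $\sum_{u\in K}(1+\zeta_u)x_u\one_{U_{W(u)}}/(1-\beta_{W(u)})$ minus twice the weight of the hit vertices of $K$. The first term has mean $1+O(\gamma^4)$ and variance $O(\delta)$, and the second has mean $O(\gamma^4)$. So $\E{(1-Y_K)_+}=O(\gamma^4)$. We always have $s(N(v))\le2e_v$, and $\E{s(N(v))}\le(1-p)(1+g)(1+O(\delta))e_v$. Since $\pr{A_v}\ge1-r_v$, it follows that
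\begin{equation}\label{future}
(1+4g)\,\E{(2-Y_K)s(N(v))\mid A_v}\le(1-p)e_v+\varepsilon .
\end{equation}

Note that $p(1-\gamma/2)+1-p=1-5\gamma^2$. Subtract \eqref{future} from \eqref{load}, multiply by $(1+\zeta_v)x_v$, and sum over $v$. Adding the sparse weight and using the lower bound on $\beta_W$, we get
\[
(1-\beta_W)(\E{Z_W}-1)\ge g\theta_W+{\sum}'x_v\Big[\big(\zeta_v+8a_v-(1-5\gamma^2)e_v\big)+\big(1-x(K)-\zeta_K-4a_K\big)-\varepsilon\Big].
\]
The first inner bracket equals $4\gamma^2e_v+\frac34d_v+a_v-\omega_v$. By Lemma \ref{decomp}(iv), the second is at least $C_1\delta+\gamma^2e_K+\frac14d_K+2a_K+\omega_K-\varepsilon$. As $\omega_K=gh_K/2$, the right side is at least
\[
\tfrac12{\sum}'x_vd_v+\tfrac g4H_W+\tfrac g{10}h_W+(1-\theta_W)C_1\delta-O(\delta).
\]
The last three terms add up to at least $C_1\delta/3$, both when $\theta_W\le1/2$ and when $\theta_W>1/2$. \qed

To bound influences, define
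\[
c_W(i)=x(Q_i\cap W)+{\sum}'x_v\,x\big(Q_i^+\cap(K\cup(N(v)\cap V_0))\big).
\]
Then $Z_W$ is a test with vector $O(c_W)$. We have $x(Q_i^+)=O(1)$, while every cluster and every neighborhood has weight $O(\delta)$ in $W$. Hence $c_W(i)=O(\delta)$ and $\sum_Wc_W(i)=O(1)$. The bounds on $r_v$ and $\beta_W$ give $\sum_im_ic_W(i)=O(H_W)$, and in the same way $\sum_{u\in V_0}x_uc_W(u)=O(H_W)$.

Apply Corollary \ref{tool} with the node tests $Z_W$ and $c_W(\bT)=\sum_{i\in\bT}c_W(i)$. As local tests take $\bar x(N(v))$ and $\tau_{\bar x}(v)$ for $v\in V_0$, where $\bar x_u=x_u\one_{U_{W(u)}}/(1-\beta_{W(u)})$ on $V_0$ and $\bar x_u=0$ elsewhere. These have influences $O(\delta)$ and mass $O(1)$. Their means are at most $1$ and $1-\gamma^5+O(\delta)$, respectively.

Fix the resulting set $T_0$ of items. Its vertices are independent in $G$ and lie in distinct parts. Since $s\le(1+g)^2\bar x$, every sparse vertex $v$ satisfies
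\begin{equation}\label{stillsparse}
s(N(v))\le1+3g,\qquad\tau_s(v)\le1-\gamma^5+O(g).
\end{equation}

\subsection{Choosing the sparse vertices}

Call an untouched part \emph{full} if $s(W)\ge1-g$. Let $\tilde s$ equal $s/s(W)$ on full parts and $s$ elsewhere, so that $\tilde s\le s/(1-g)$. For the other untouched parts put $q_W=1-s(W)>g$, and let $\tilde y_v=y_v/q_W$ on their dense vertices. Let $\tilde y_v=0$ on all other vertices.

By \eqref{stillsparse}, Proposition \ref{sparse} applies to the support of $\tilde s$, with $\ep=\gamma^5/2$. We use the local tests
\[
\ell_K(T)=\sum_{u\in K}\tilde y_u|T\cap W(u)|,\qquad\ell_v(T)=\sum_{u\in N^*(v)}\tilde y_u|T\cap W(u)|
\]
for all clusters $K$ and dense vertices $v$. The node tests are
\[
X_W(T)={\sum}'\tilde y_v\ell_K(T),\qquad D_W(T)={\sum}'\tilde y_v|N(v)\cap T|,\qquad c_W(T).
\]
This system is $O(g^{-2})$-bounded. At $\tilde s$, the tests $X_W$ and $D_W$ have value $O(H_W/g^2)$, and $c_W$ has value $O(H_W)$. Fix the resulting set $T$. Call a part \emph{open} if it is touched by neither $T_0$ nor $T$. Open parts are not full.

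Put $\phi_K=1+\ell_K(T)-\ell_K(\tilde s)$, so that $|\phi_K-1|\le g$. Let $y'_v=\phi_K\tilde y_v$ if $v\in K$ lies in an open part and has no neighbor in $T$, and let $y'_v=0$ otherwise. Since $\tilde y(K)-\ell_K(\tilde s)\le y(K)\le1$, we have
\[
y'(K)\le\phi_K\big(\tilde y(K)-\ell_K(T)\big)\le\phi_K(2-\phi_K)\le1 .
\]
For an open part $W$,
\[
y'(W)\ge\tilde y(W)+X_W(T)-X_W(\tilde s)-(1+g)D_W(T).
\]
Moreover, the definition of $Z_W$ gives
\[
\tilde y(W)-(1+g)D_W(\tilde s)\ge\frac{Z_W-s(W)}{q_W}=1+\frac{Z_W-1}{q_W} .
\]
Now use Lemma \ref{mean} and the bounds on the node tests from both stages. The errors proportional to masses add up to $O(\eta/g^2)H_W$. So every open part satisfies
\begin{equation}\label{deficit}
y'(W)\ge1+\frac1{2q_W}{\sum}'x_vd_v+\frac g5H_W+\frac{C_1\delta}3-z_W,\qquad c_W(T_0)+c_W(T)\le O(H_W)+z_W .
\end{equation}
Here $z\ge0$ and $z(S)\le B\delta|S|+O(\eta/g)\,\partial S$, where $B$ depends only on $\gamma$, $g$ and $\eta$.

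\subsection{Choosing the dense vertices}

We pass the deficits $z_W$ through the clusters. Put $\Gamma'(W,W')=\sum_Ky'(W\cap K)\,y'(W'\cap K)$. Call a dense vertex \emph{dead} if $y'_v=0$; otherwise $y'_v\ge0.8x_v$. A dead vertex lies in $Q_i^+$ for some $i\in T_0\cup T$, and it lies in $Q_i$ for some such $i$ if its part is open.

Let $S$ be a set of open parts. In the identity
\[
\partial S=\sum_{W\in S}\theta_W+\Gamma(S,\bar S),
\]
the pairs involving a dead vertex contribute at most $2\sum_{W\in S}(c_W(T_0)+c_W(T))$. The other pairs contribute at most $2\Gamma'(S,\bar S)$. By \eqref{deficit}, $\partial S\le2\Gamma'(S,\bar S)+O(H(S)+z(S))$. Substituting this into the bound on $z(S)$ gives
\[
z(S)\le2B\delta|S|+\tfrac g5H(S)+\tfrac12\Gamma'(S,\bar S).
\]
By Gale's theorem, there is a flow between the open parts, with capacities $\Gamma'/2$, whose net inflow at $W$ is at least $z_W-2B\delta-gH_W/5$.

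We realize the flow from $W'$ to $W$ by moving weight from $W'\cap K$ to $W\cap K$, in proportion to $y'(W\cap K)\,y'(W'\cap K)$. Within a cell we rescale uniformly. Since $y'(K)\le1$, this yields weights $y''$ with $y'/2\le y''\le3y'/2$ and $y''(K)=y'(K)\le1$. For every open part,
\begin{equation}\label{final}
y''(W)\ge1+\frac1{2q_W}{\sum}'x_vd_v+\frac{C_1\delta}4 .
\end{equation}

We check the hypotheses of Proposition \ref{dense}. We have $y''_v\le2\tilde y_v\le6x_v/q_W$, so every cell has weight at most $\delta'=12\delta/g$. The test $\ell_v$ gives
\[
y''(N^*(v))\le2\big(\tilde y(N^*(v))-\ell_v(T)\big)\le2\big(y(N^*(v))+|\ell_v(T)-\ell_v(\tilde s)|\big)\le7d_v+\delta^{0.95}=:\sigma_v .
\]
Since $d_v\le2\gamma$, we have $\delta'\le\sigma_v\le\ep_1$, and
\[
5\delta'+5{\sum}'y''_v\sigma_v^{1.1}\le5\delta'+\frac{60}{q_W}{\sum}'x_v\big((7d_v)^{1.1}+\delta^{1.04}\big)\le\frac1{2q_W}{\sum}'x_vd_v+\frac{C_1\delta}4 .
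\]
By \eqref{final}, Proposition \ref{dense} applies with $\delta'$ to the support of $y''$, and gives an independent transversal of the open parts. The support of $y''$ contains no neighbor of a vertex of $T_0$ or $T$. Together with these vertices we obtain an independent transversal of $G$. This proves Theorem \ref{normal}, and with it Theorem \ref{main}. \qed

\section{A lower bound and clique-free transversals}\label{sec:rest}

Our construction combines complete multipartite graphs with the example of Szab\'o and Tardos. Haxell and Wdowinski \cite{HW} developed this way of joining graphs with no independent transversal, and used it to obtain counterexamples to Reed's conjecture.

\medskip
\noindent{\bf Proof of Proposition \ref{lower}.}\, Put $k=\lceil\Delta/\mu\rceil+1$, and write $\Delta=(k-1)m+r$ with $0\le r<k-1$. A \emph{gadget} has $k$ parts and consists of $k-1$ disjoint complete $k$-partite graphs, each with one class in every part. In each of these graphs, $r$ classes have size $m+1$ and the others have size $m$. The gadget has maximum degree at most $\Delta$ and local degree at most $\mu$. It has no independent transversal, by the pigeonhole principle. If the larger classes are distributed cyclically, then its parts have size at least $\Delta-1$, and exactly $\Delta$ when $r=0$. Taking $\mu=1$ already shows that $M(\Delta,\mu)\ge1$ for all $\mu$.

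Now take the graph of \cite{ST}: a disjoint union of copies of $K_{\Delta,\Delta}$, with parts of size $2\Delta-1$ and no independent transversal. For each of its parts take a new gadget. List the vertices of the part so that those from the same side of a $K_{\Delta,\Delta}$ are consecutive, and deal them cyclically into the $k$ parts of the gadget. The local degree is still at most $\mu$, because $\lceil\Delta/k\rceil\le\mu$.

An independent transversal of the new graph would use a dealt vertex in every gadget, which is impossible. Each part has gained at least $\lfloor(2\Delta-1)/k\rfloor\ge\lfloor\mu/2\rfloor$ vertices, and this gives the first claim. If $\mu$ divides $\Delta$ and $\Delta\ge2\mu^2$, then $r=0$ and $(2\Delta-1)/k\ge2\mu-1$, which gives the second. \qed

\noindent{\bf Proof of Theorem \ref{cliquefree}.}\, We use the reduction from \cite{LS}, attributed there to Alon. Take a coloring of $V(G)$ with $s-1$ colors and as few monochromatic edges as possible. The monochromatic edges form a graph with maximum degree at most $\lfloor\Delta/(s-1)\rfloor$ and local degree at most $\mu$. By Theorem \ref{main}, this graph has an independent transversal. That transversal is properly $(s-1)$-colored in $G$, so it contains no $K_s$. \qed

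\section{Concluding Remarks}

\begin{itemize}
\item We have shown that $M(\Delta,\mu)=\Theta(\mu)$ for $1\le\mu\le\Delta$, but we have not determined the best constant. Our proof gives a very large $C$, while Proposition \ref{lower} shows only that $C\ge2$. Do parts of size $\Delta+2\mu$ always suffice? For $\mu=1$ this would mean that the example of Bohman and Holzman is extremal.

\item Theorem \ref{main} finds one transversal under a maximum degree condition. It would be interesting to know whether an additive term $O(\mu)$ is also enough in the average degree theorems of \cite{GS,KK}, or in the packing theorem of \cite{Zh}.

\item Loh and Sudakov also asked whether parts of size $(1+o(1))\Delta$ suffice when there are only $o(\Delta^2)$ edges between any two parts. Our argument uses the local degree to bound the influence of a single vertex on a part, and it does not answer this question.
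\end{itemize}

\end{document}
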